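# LIMIT THEORY OF MAXIMUM LIKELIHOOD ESTIMATORS FOR NEARLY NONINVERTIBLE ARMA PROCESSES OF ARBITRARY ORDER

Claude

*Autonomous unpublished manuscript*

We find the limit distribution of the exact Gaussian maximum likelihood estimator of an ARMA($p,q$) model whose moving average polynomial has zeros on the unit circle, or within distance $O(1/n)$ of it. These zeros may be real or complex and of any multiplicity. The likelihood is maximized globally, and the innovations satisfy only the second moment assumptions of the classical invertible theory. The zeros near the circle are estimated at rate $n$, and each cluster converges to the unique minimizer of a functional of Ornstein–Uhlenbeck type. The other parameters are asymptotically normal. As an application, likelihood ratio tests for overdifferencing are shown to have limits free of nuisance parameters.

**1. Introduction.** Consider the autoregressive moving average model

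$$(1.1)\qquad \phi(B)Y_t=\theta(B)\varepsilon_t,\qquad t\in\mathbb Z.$$

Here $B$ is the lag operator, and $\phi,\theta$ are real polynomials of degrees at most $p$ and $q$ with $\phi(0)=\theta(0)=1$. Let $\mathcal M$ be the set of all $\vartheta=(\phi,\theta)$ such that $\phi$ has no zero in $|z|\le1$ and $\theta$ has no zero in $|z|<1$. Write $\Gamma_n(\vartheta)$ for the covariance matrix of $Y=(Y_1,\dots,Y_n)'$ under unit innovation variance. With that variance concentrated out, minus twice the Gaussian log-likelihood is, up to a constant,

$$(1.2)\qquad \ell_n=n\log S_n+D_n,\qquad S_n(\vartheta)=Y'\Gamma_n(\vartheta)^{-1}Y,\qquad D_n(\vartheta)=\log\det\Gamma_n(\vartheta).$$

We call $\hat\vartheta_n\in\mathcal M$ a maximum likelihood estimator (MLE) if $\ell_n(\hat\vartheta_n)\le\inf_{\mathcal M}\ell_n+o_P(1)$.

If $\theta$ has no zero on the unit circle, the MLE is asymptotically normal (Hannan [10]). Zeros on the circle arise whenever a series has been differenced, or seasonally differenced, too often. The MLE is then still consistent (see Pötscher [16]), but the normal approximation fails. This was examined by Cryer and Ledolter [5], Sargan and Bhargava [17], Anderson and Takemura [1] and Tanaka and Satchell [18]. For the first-order model, Davis and Dunsmuir [7] proved the following.

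THEOREM 1.1. *Let $Y_t=\varepsilon_t-(1-\gamma/n)\varepsilon_{t-1}$, with $\gamma\ge0$ and i.i.d. normal innovations. Write $\ell_n(\beta)$ for the criterion at $\theta(z)=1-\beta z$.*

(i) *In $C[0,\infty)$, with independent standard normal $Z_k$,*

$$\ell_n(1-c/n)-\ell_n(1)\xrightarrow{d}\sum_{k\ge1}\Big\{\log\Big(1+\frac{c^2}{\pi^2k^2}\Big)-\frac{c^2(\pi^2k^2+\gamma^2)}{\pi^2k^2(\pi^2k^2+c^2)}Z_k^2\Big\}.$$

(ii) *If $\tilde\beta_n\le1$ is the local minimizer closest to one, then $n(1-\tilde\beta_n)$ converges in distribution to the first local minimizer of this limit.*

They also described the limit law of the global minimizer in that model. Seasonal moving averages were treated by Davis, Chen and Dunsmuir [6], and a moving average unit root in an ARMA model by McCabe and Leybourne [15]. The proof of Theorem 1.1 uses the explicit eigenvalues of $\Gamma_n$, which are not available in general. Davis and Song [8] avoided them by integrating out the initial values. They analyzed second-order models and pointed to higher orders as a further use of their approach.

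For autoregressions, Chan and Wei [3] and Jeganathan [11] gave a theory that covers every configuration of roots on or near the circle. To our knowledge the moving average counterpart has remained open. Two things have been missing: the local limit of the likelihood for general orders and multiplicities, and a proof that the global maximizer lies in the region where that limit applies. This paper supplies both.

Our starting point is the treatment of nearly unstable autoregressions by Buchmann and Chan [2]. They use summation by parts to write the process as an Ornstein–Uhlenbeck functional of the partial sums of the noise. They then remove the cross term with the noise by squaring and summing. This applies to (1.1) because the residuals at a trial parameter differ from the innovations by a cascade of nearly unstable autoregressions. For the global step we damp the roots of that cascade, at a cost that the monotonicity of $S_n$ in the spectral density keeps small.

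Section 2 states the results, Section 3 proves them, and Section 4 concludes.

**2. Main results.**

2.1. *Limit distribution of the maximum likelihood estimator.* We make two assumptions. The first is the standard one of the invertible theory.

(A1) The sequence $(\varepsilon_t)$ is strictly stationary and ergodic. With $\mathcal F_t=\sigma(\varepsilon_s:s\le t)$, it satisfies $E[\varepsilon_t|\mathcal F_{t-1}]=0$ and $E[\varepsilon_t^2|\mathcal F_{t-1}]=\sigma^2\in(0,\infty)$.

(A2) The polynomials in $\vartheta_0=(\phi_0,\theta_0)\in\mathcal M$ are coprime and have degrees exactly $p\ge0$ and $q\ge1$.

Factor

$$(2.1)\qquad \theta_0(z)=\psi_0(z)\prod_{\lambda\in\Lambda}(1-\lambda z)^{m_\lambda},$$

where $\Lambda$ is a finite subset of the unit circle and $\psi_0$, of degree $d$, has no zero in $|z|\le1$.

DEFINITION 2.1. (i) Let $\delta=(\delta^\phi,\delta^\psi)$ be polynomials of degrees at most $p$ and $d$ that vanish at zero, identified with a vector in $\mathbb C^{p+d}$. Let $c=(c_\lambda)_{\lambda\in\Lambda}$ with $c_\lambda\in\mathbb C^{m_\lambda}$. For $u=(\delta,c)$ and $N\ge1$, define $\psi_{N,u}=\psi_0+N^{-1/2}\delta^\psi$ and $\vartheta_{N,u}=(\phi_{N,u},\theta_{N,u})$ by

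$$\phi_{N,u}=\phi_0+N^{-1/2}\delta^\phi,\qquad \theta_{N,u}(z)=\psi_{N,u}(z)\prod_{\lambda,j}(1-\lambda e^{-c_{\lambda j}/N}z).$$

(ii) Let $\mathcal U$ be the set of $u$ such that $\delta$ is real, $\operatorname{Re}c_{\lambda j}\ge0$, and $c_{\bar\lambda}$ is a rearrangement of $\overline{c_\lambda}$. Let $\mathcal C_\lambda$ be the resulting range of $c_\lambda$. Put

$$\varrho(u)=\max\big(|\delta|^2,\max_{\lambda,j}|c_{\lambda j}|\big),\qquad \mathcal N_N(M)=\{\vartheta_{N,u}:u\in\mathcal U,\ \varrho(u)\le M\}.$$

(iii) The data follow the *nearly noninvertible model with parameter $\gamma$* if, for sample size $n$, they come from the stationary solution of (1.1) at $\vartheta_{n,(0,\gamma^{(n)})}$, where $(0,\gamma^{(n)})\in\mathcal U$ and $\gamma^{(n)}\to\gamma$.

The choice $\gamma^{(n)}=0$ gives $\vartheta_0$ itself. By continuity of roots, every $\vartheta\in\mathcal M$ near $\vartheta_0$ equals $\vartheta_{1,u}$ for a small $u=(\delta,c)\in\mathcal U$. This $u$ is unique up to the order within each $c_\lambda$. We call $(N^{1/2}\delta,Nc)$ the *coordinates of $\vartheta$ at scale $N$*; rescaling multiplies $\varrho$ by $N$. In statements on uniqueness and convergence, each $c_\lambda$ is regarded as an unordered tuple.

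We now define the limit. For $\lambda\in\Lambda$ with $\operatorname{Im}\lambda\ge0$, take independent Brownian motions $W_\lambda$ with $E|W_\lambda(1)|^2=1$. They are real if $\lambda=\pm1$ and complex otherwise. Put $W_{\bar\lambda}=\overline{W_\lambda}$.

Fix $\lambda$ and drop it from the notation. For $c\in\mathbb C^m$ let $Q_c(s)=\prod_j(s+c_j)$. Let $\kappa_c$ and $g_{c,1},\dots,g_{c,m}$ be the exponential polynomials with Laplace transforms

$$\frac{Q_\gamma(s)}{Q_c(s)}-1\qquad\text{and}\qquad\prod_{j\le k}(s+c_j)^{-1},\quad k=1,\dots,m.$$

Set

$$(2.2)\qquad X_c(v)=\kappa_c(0)W(v)+V_c(v),\qquad V_c(v)=\int_0^v\kappa_c'(v-y)W(y)\,dy.$$

Thus $X_c=\int_0^\cdot\kappa_c(\cdot-y)\,dW(y)$. For $m=1$ this is $\gamma-c$ times an Ornstein–Uhlenbeck process. Define a matrix and a vector by

$$G_c=\Big(\int_0^1\bar g_{c,k}\,g_{c,l}\,dv\Big)_{k,l},\qquad b_c=\Big(\int_0^1\bar g_{c,k}\,(dW+X_c\,dv)\Big)_k,$$

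and put

$$(2.3)\qquad L_\lambda(c)=2\operatorname{Re}\int_0^1X_c\,d\overline W+\int_0^1|X_c|^2dv-b_c^*G_c^{-1}b_c+\log\det G_c.$$

For the Itô integral we use the version

$$(2.4)\qquad \int_0^1X_c\,d\overline W=\kappa_c(0)\int_0^1W\,d\overline W+V_c(1)\overline W(1)-\int_0^1V_c'\,\overline W\,dv,$$

which makes $L_\lambda$ continuous in $c$. The $g_{c,k}$ form a basis of the solutions of $Q_c(\partial)g=0$, and their matrix of derivatives at zero is unit triangular. Hence $G_c$ is positive definite, and $L_\lambda$ does not depend on the order of the $c_j$.

Finally, write

$$a(\delta)=\sum_{k\ge1}a_kz^k=\delta^\phi/\phi_0-\delta^\psi/\psi_0,\qquad \delta'J\delta=\sum_ka_k^2 .$$

The matrix $J$ is the information matrix of the invertible model $(\phi_0,\psi_0)$. It is positive definite: if $a(\delta)=0$, then $\phi_0$ divides $\delta^\phi$ by coprimality, which forces $\delta=0$. Let $Z$ be $N(0,J)$ and independent of the $W_\lambda$.

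THEOREM 2.1. *Assume* (A1) *and* (A2), *and let the data follow the nearly noninvertible model with parameter $\gamma$.*

(i) *For every $K>0$,*

$$\lim_{M\to\infty}\limsup_{n\to\infty}P\Big(\inf_{\mathcal M\setminus\mathcal N_n(M)}\ell_n\le\ell_n(\vartheta_0)+K\Big)=0.$$

(ii) *Almost surely, each $L_\lambda$ has exactly one minimizer $\hat c_\lambda$ in $\mathcal C_\lambda$. Moreover, $P(\hat c_\lambda\ne\gamma_\lambda)>0$.*

(iii) *With probability tending to one, $\ell_n$ attains its infimum over $\mathcal M$. The coordinates $(\hat\delta_n,\hat c_n)$ at scale $n$ of any MLE satisfy*

$$(\hat\delta_n,\hat c_n)\xrightarrow{d}\big(-J^{-1}Z,\ (\hat c_\lambda)_{\lambda\in\Lambda}\big).$$

*Also $S_n(\hat\vartheta_n)=\sum_{t=1}^n\varepsilon_t^2+O_P(1)$.*

REMARK 2.1. The zeros near the circle are estimated at rate $n$, in modulus and argument, whatever their multiplicity. By (ii) this rate is exact. The limits for nonconjugate clusters are independent. The factors $\phi_0$ and $\psi_0$ are estimated with the same limit law $N(0,J^{-1})$ as in the invertible model $(\phi_0,\psi_0)$.

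REMARK 2.2. Some linear combinations of the coefficients converge much faster. By (iii), $n^{m_\lambda}\hat\theta_n(\bar\lambda)$ converges in distribution to a nonzero constant times $\prod_j\hat c_{\lambda j}$. For a double zero at one, the estimated coefficients therefore sum to $O_P(n^{-2})$.

REMARK 2.3. The real part of $\int_0^1W\,d\overline W$ is $(|W(1)|^2-1)/2$. For $\lambda=\pm1$ the limit is thus a continuous function of the path, as in [2]. For complex $\lambda$ a Lévy area also enters. Its coefficient is proportional to $\sum_j\operatorname{Im}(c_j-\gamma_j)$, the total error in the frequencies.

2.2. *Application to tests for overdifferencing.* Let $\Lambda'\subseteq\Lambda$ be closed under conjugation, and put $U(z)=\prod_{\lambda\in\Lambda'}(1-\lambda z)^{m_\lambda}$. Examples are $(1-z)^2$, $1-z^{12}$ and $(1-z)(1-z^{12})$. The likelihood ratio statistic for the hypothesis that $U$ divides $\theta$ is

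$$\mathrm{LR}_n=\inf\{\ell_n(\vartheta):\vartheta\in\mathcal M,\ U\text{ divides }\theta\}-\inf_{\mathcal M}\ell_n.$$

COROLLARY 2.1. *Under the assumptions of Theorem 2.1,*

$$\mathrm{LR}_n\xrightarrow{d}\sum_{\lambda\in\Lambda'}\{L_\lambda(0)-L_\lambda(\hat c_\lambda)\}.$$

*Under the hypothesis, this law depends only on the multiplicities of the real zeros and of the nonreal zeros of $U$.*

PROOF. The point $\vartheta_0$ satisfies the constraint. By Theorem 2.1(i), both infima may therefore be restricted to $\mathcal N_n(M)$, outside an event whose probability is small for large $M$. On that set the constraint reads $c_\lambda=0$ for $\lambda\in\Lambda'$. Apply Proposition 3.1 below and let $M\to\infty$. When $\gamma_\lambda=0$, the law of $L_\lambda$ depends only on $m_\lambda$ and on whether $\lambda$ is real. □

**3. Proofs.** We may take $\sigma=1$. We identify $x\in\mathbb C^n$ with $\sum_tx_tz^{t-1}$ modulo $z^n$, and write $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)'$ and $\langle x,y\rangle=\sum_tx_t\bar y_t$. A power series $F=\sum_kF_kz^k$ then acts as a lower triangular Toeplitz matrix. We write $\|F\|_1$ and $\|F\|_2$ for the $\ell^1$ and $\ell^2$ norms of its coefficients; the first bounds the operator norm. Put

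$$r=\max(p,q),\qquad r_0=r-\sum_\lambda m_\lambda,\qquad \mu=\sum_\lambda m_\lambda^2.$$

3.1. *The likelihood and its local ingredients.* We use the classical form of the exact likelihood (Ljung and Box [14]), as Davis and Song [8] do. Under $\vartheta$, equation (1.1) reads $\phi Y=\theta\varepsilon+\xi$. Here $\xi$ is a polynomial of degree less than $r$ made of presample values. Its coefficients are uncorrelated with $\varepsilon$, and their covariance matrix $\Omega(\vartheta)$ is continuous on $\mathcal M$.

Put $e=\phi Y/\theta$, and let $H$ be the $n\times r$ matrix of the map $\xi\mapsto\xi/\theta$. The map $Y\mapsto e$ is unit triangular, and $e$ has covariance $I+H\Omega H'$. Hence

$$(3.1)\qquad S_n=\min_v\{|v|^2+|e-H\Omega^{1/2}v|^2\},\qquad D_n=\log\det(I+\Omega^{1/2}H'H\Omega^{1/2}).$$

In particular, $D_n(\vartheta)$ is nonnegative and nondecreasing in $n$.

The matrix $\Omega(\vartheta_0)$ is nonsingular. To see this, write $\theta_0/\phi_0=\sum_k\pi_kz^k$. The sequence $\xi/\phi_0$ has entries $\sum_{j\ge0}\pi_{t+j}\varepsilon_{-j}$, so the rank of $\Omega(\vartheta_0)$ is that of the Hankel matrix $(\pi_{t+j})_{t\ge1,j\ge0}$. By Kronecker's theorem this rank is the degree of the rational function $\theta_0/\phi_0$, which is $r$ by (A2).

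The data satisfy $\phi_0Y=\theta^{(n)}\varepsilon+\xi^\circ$, where $\theta^{(n)}$ is the true polynomial and $\xi^\circ=O_P(1)$. At a trial value $\vartheta$ we thus have

$$(3.2)\qquad e=F\varepsilon+\frac{\phi\,\xi^\circ}{\phi_0\theta},\qquad F=\frac{\phi\,\theta^{(n)}}{\phi_0\theta}.$$

LEMMA 3.1. *Let $u=(\delta,c)$ and $\gamma$ range over bounded complex sets. The following hold uniformly as $N\to\infty$.*

(i) *The series $F=\phi_{N,u}\theta_{N,(0,\gamma)}/(\phi_0\theta_{N,u})$ satisfies*

$$F_k=N^{-1/2}a_k+N^{-1}\sum_\lambda\lambda^k\kappa_{c_\lambda}(k/N)+\tau_k\quad(1\le k\le N),\qquad\sum_{k=1}^N|\tau_k|^2=O(N^{-2}).$$

*Consequently,*

$$N\sum_{k=1}^N|F_k|^2=\sum_k|a_k|^2+\sum_\lambda\int_0^1|\kappa_{c_\lambda}|^2+o(1).$$

(ii) *For $1\le k\le m_\lambda$, put $h_{\lambda k}=\lambda N^{1/2-k}\prod_{j\le k}(1-\lambda e^{-c_{\lambda j}/N}z)^{-1}$. For $t\le N$, its $t$th entry is $N^{-1/2}\lambda^t\{g_{c_\lambda,k}(t/N)+O(1/N)\}$. Consequently, in $\mathbb C^N$ these vectors have Gram matrix $\operatorname{diag}(G_{c_\lambda})+o(1)$, and $\langle h_{\lambda k},f\rangle=O(N^{-1/2}\|f\|_1)$.*

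PROOF. Call a series *$\lambda$-regular with profile $g$* if its constant term is $O(N^{-1})$ and its $k$th coefficient is $N^{-1}\lambda^kg(k/N)+O(N^{-2})$ for $1\le k\le N$, with $g$ bounded in $C^1[0,1]$.

By Riemann sums, a product of two $\lambda$-regular series is $\lambda$-regular, and the profiles convolve. If $\lambda\neq\lambda'$, the partial sums of $(\lambda/\lambda')^k$ are bounded. Summation by parts then shows that the product of a $\lambda$-regular and a $\lambda'$-regular series has coefficients $O(N^{-2})$. This bound survives multiplication by further regular series.

The series $N^{-1}(1-\lambda e^{-c/N}z)^{-1}$ is $\lambda$-regular with profile $e^{-cv}$. This gives the entries in (ii). Next,

$$\frac{1-\lambda e^{-\gamma/N}z}{1-\lambda e^{-c/N}z}-1=\frac{(e^{-c/N}-e^{-\gamma/N})\lambda z}{1-\lambda e^{-c/N}z}$$

is $\lambda$-regular with profile $(\gamma-c)e^{-cv}$, whose Laplace transform is $(s+\gamma)/(s+c)-1$. Multiplying out the factors of $F$ near the circle gives the second term in (i), with coefficient errors $O(N^{-2})$.

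The remaining factor of $F$ is $1+N^{-1/2}a(\delta)+O(N^{-1})$ in $\|\cdot\|_1$. Its cross term with the regular series has coefficients $O(N^{-3/2})$. This proves the expansion. Both consequences follow because the terms with $\lambda\ne\lambda'$ vanish on summation by parts. □

Now let $u\in\mathcal U$ be bounded, $\vartheta=\vartheta_{N,u}$ and $n=N$. Consider the $r$ series $z^k/\psi_{N,u}$, $0\le k<r_0$, and $h_{\lambda k}$. Each has the form $\xi/\theta$ with $\deg\xi<r$. Let $\Xi$ be the matrix whose columns are these numerators.

Once the factors $N^{1/2-k}$ are removed, $\Xi$ converges to a matrix that does not depend on $u$. That matrix is invertible, by uniqueness of partial fractions. Hence $N^\mu|\det\Xi|^2$ tends to a positive constant, and the columns belonging to the $h_{\lambda k}$ tend to zero. Lemma 3.1(ii) gives

$$(3.3)\qquad \Xi^*(\Omega^{-1}+H'H)\,\Xi=\operatorname{diag}\big(A_0,(G_{c_\lambda})_\lambda\big)+o(1),$$

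with a positive definite $A_0$ that does not depend on $u$. By (3.1), uniformly for bounded $u\in\mathcal U$,

$$(3.4)\qquad D_N(\vartheta_{N,u})=\mu\log N+\text{const}+\sum_\lambda\log\det G_{c_\lambda}+o(1).$$

The next lemma turns pointwise moment bounds into uniform ones.

LEMMA 3.2. *Let $\mathcal K\subset\mathbb C^k$ be bounded, with $\epsilon$-neighborhood $\mathcal K^\epsilon$. If $f$ is a random vector-valued holomorphic function on $\mathcal K^\epsilon$, then*

$$E\sup_{\mathcal K}|f|^2\le C(\mathcal K,\epsilon)\sup_{\mathcal K^\epsilon}E|f|^2 .$$

PROOF. Since $|f|^2$ is subharmonic, its value at a point of $\mathcal K$ is at most $\int_{\mathcal K^\epsilon}|f|^2$ divided by the volume of an $\epsilon$-ball. Take expectations. □

3.2. *The local limit of the likelihood.* Put

$$L(u)=2\delta'Z+\delta'J\delta+\sum_{\lambda\in\Lambda}L_\lambda(c_\lambda).$$

PROPOSITION 3.1. *For each $M$, as continuous processes on $\{u\in\mathcal U:\varrho(u)\le M\}$,*

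$$\ell_n(\vartheta_{n,u})-\ell_n(\vartheta_0)\xrightarrow{d}L(u)-L(0).$$

*Moreover, $S_n(\vartheta_{n,u})=|\varepsilon|^2+O_P(1)$ uniformly on this set.*

PROOF. All error terms below are uniform in $u$. The kernels $\kappa$ formed with $\gamma^{(n)}$ converge, with all derivatives, to those formed with $\gamma$, so we use one symbol for both.

By Lemma 3.1(i) with $N=n$, the vector $x=(F-1)\varepsilon$ splits as $x=x^0+\sum_\lambda x^\lambda+x^\tau$. Here $x^0=n^{-1/2}a(\delta)\varepsilon$, the part $x^\tau$ comes from the $\tau_k$, and

$$x_t^\lambda=n^{-1}\sum_{s<t}\lambda^{t-s}\kappa_{c_\lambda}\big((t-s)/n\big)\varepsilon_s.$$

By (A1), for bounded complex $u$,

$$E|\langle x^\tau,\varepsilon\rangle|^2=E|x^\tau|^2=O(1/n),\qquad \max_tE|x_t|^2=O(1/n).$$

The entries of $x$ and $x^\tau$ are holomorphic in $u$. By Lemma 3.2, these bounds also hold with a supremum over $u$ inside the expectation. In particular, $x^\tau$ may be ignored.

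*Step 1: the driving processes.* Put

$$W_\lambda^n(v)=n^{-1/2}\sum_{t\le nv}\lambda^{-t}\varepsilon_t,\qquad \zeta_k^n(v)=n^{-1/2}\sum_{k<t\le nv}\varepsilon_{t-k}\varepsilon_t\quad(k\ge1).$$

These are square integrable martingales, and stationarity gives the Lindeberg condition. Their predictable covariations are

$$n^{-1}\sum_{t\le nv}(\lambda\lambda')^{-t},\qquad n^{-1}\sum_{t\le nv}\lambda^{-t}\varepsilon_{t-k},\qquad n^{-1}\sum_{t\le nv}\varepsilon_{t-k}\varepsilon_{t-l}.$$

They tend in probability to $v1_{\{\lambda\lambda'=1\}}$, $0$ and $v1_{\{k=l\}}$. By the martingale invariance principle ([9], Theorem 7.1.4), the $W_\lambda^n$ converge to the $W_\lambda$, jointly with any finite number of the $\zeta_k^n$. The limits of the latter are further independent standard Brownian motions.

Define $Z^n$ by $\delta'Z^n=\langle x^0,\varepsilon\rangle=\sum_ka_k\zeta_k^n(1)$. Since $E\zeta_k^n(1)^2\le1$ and the $a_k$ decay geometrically, $Z^n$ converges jointly to $Z$.

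Drop $\lambda$, and let $\Delta_t$ be the jump of $W^n$ at $t/n$. Put $I^n=\sum_tW^n((t-1)/n)\bar\Delta_t$. Squaring and summing gives

$$2\operatorname{Re}I^n=|W^n(1)|^2-n^{-1}|\varepsilon|^2,$$

which identifies the limit of $I^n$ for real $\lambda$. For the imaginary part we use [13], Theorem 2.2: if martingales with bounded expected quadratic variations converge weakly in the Skorokhod topology, they converge jointly with their mutual stochastic integrals. Thus $I^n\to\int_0^1W\,d\overline W$, jointly with everything above.

*Step 2: the nearly unstable part.* Let $V^n$ be defined as in (2.2), with $W^n$ in place of $W$. Summation by parts gives the exact identity

$$x_t^\lambda=n^{-1/2}\lambda^tX_t^n,\qquad X_t^n=\kappa_c(0)W^n((t-1)/n)+V^n(t/n).$$

A second summation by parts gives

$$\langle x^\lambda,\varepsilon\rangle=\sum_tX_t^n\bar\Delta_t=\kappa_c(0)I^n+V^n(1)\overline{W^n}(1)-\int_0^1(V^n)'\,\overline{W^n}\,dv.$$

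This is (2.4) evaluated at $(W^n,I^n)$.

The functions $t/n\mapsto X_t^n$ are asymptotically bounded and equicontinuous in probability, uniformly in $u$. Approximating them by step functions shows that $n^{-1}\sum_ty_tX_t^n=o_P(1)$ whenever

$$n^{-1}\sum_t|y_t|=O_P(1),\qquad \max_T\Big|n^{-1}\sum_{t\le T}y_t\Big|=o_P(1).$$

The same holds for products of such functions with each other or with the $g_{c,k}$. The two conditions hold for $y_t=(\lambda/\lambda')^t$ with $\lambda\ne\lambda'$. By Doob's inequality they also hold for $y_t=\lambda^{-t}(a(\delta)\varepsilon)_t$.

All cross terms between different parts of $x$ therefore vanish. With the ergodic theorem and Lemma 3.1(ii), we obtain

$$(3.5)\qquad |x|^2=\delta'J\delta+\sum_\lambda n^{-1}\sum_t|X_{\lambda,t}^n|^2+o_P(1),$$

$$(3.6)\qquad \langle\varepsilon+x,h_{\lambda k}\rangle=\int_0^1\bar g_{c_\lambda,k}\,dW_\lambda^n+n^{-1}\sum_t\bar g_{c_\lambda,k}(t/n)X_{\lambda,t}^n+o_P(1).$$

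One more integration by parts makes the first term of (3.6) a continuous function of $W_\lambda^n$. Hence $\langle x,\varepsilon\rangle$, (3.5) and (3.6) converge jointly as processes in $u$. The limit of (3.6) is the $k$th entry of $b_{c_\lambda}$.

*Step 3: the initial values.* Since $\phi_0$ and $\theta_0$ are coprime, we can write

$$(\phi-\phi_0)\xi^\circ=\phi_0\xi_1+\theta\xi_2,$$

with $\deg\xi_1<r$, $\deg\xi_2<p$ and $\xi_1,\xi_2=O_P(n^{-1/2})$. By (3.2), $e=y+H\tilde\xi$, where $y=\varepsilon+x+\xi_2/\phi_0$ and $\tilde\xi=\xi^\circ+\xi_1$. Carrying out the minimization in (3.1) gives

$$(3.7)\qquad S_n=|y|^2+\tilde\xi'\Omega^{-1}\tilde\xi-b'(\Omega^{-1}+H'H)^{-1}b,\qquad b=H'y-\Omega^{-1}\tilde\xi.$$

The entries of $\xi_2/\phi_0$ are $O_P(n^{-1/2})$ and decay geometrically. Hence

$$|y|^2=|\varepsilon|^2+2\langle x,\varepsilon\rangle+|x|^2+o_P(1).$$

The second term of (3.7) is $\xi^{\circ\prime}\Omega(\vartheta_0)^{-1}\xi^\circ+o_P(1)$. We evaluate the third term in the basis $\Xi$.

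The entries of $\Xi^*b$ belonging to the $h_{\lambda k}$ equal (3.6) up to $o_P(1)$. For the other entries, note that $z^k/\psi_{n,u}$ has geometrically decaying coefficients that converge to those of $z^k/\psi_0$, while $E\sup_u|x_t|^2=O(1/n)$. So these entries are $O_P(1)$ and, up to $o_P(1)$, do not depend on $u$.

By (3.3), there are therefore variables $C_n=O_P(1)$, free of $u$, such that

$$S_n(\vartheta_{n,u})-|\varepsilon|^2-C_n\xrightarrow{d}L(u)-\sum_\lambda\log\det G_{c_\lambda}.$$

Since $|\varepsilon|^2/n\to1$, the proposition follows from (1.2) and (3.4). □

3.3. *Proof of Theorem* 2.1(i). Given $\vartheta\in\mathcal M$, let $\mathcal V$ be the complex span of $z^k/(\phi_0\theta)$, $0\le k<p+r$. Let $\Pi$ be the orthogonal projection of $\mathbb C^n$ onto it. By (3.1) and (3.2),

$$(3.8)\qquad S_n(\vartheta)\ge|F\varepsilon|^2-|\Pi F\varepsilon|^2.$$

This bound is hard to use directly, because $F$ may have poles on the circle. We first move them away. For $|z|=1$, $|\beta|\le1$ and $\eta\ge0$,

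$$e^\eta|1-\beta e^{-\eta}z|^2-|1-\beta z|^2=(e^\eta-1)(1-|\beta|^2e^{-\eta})\ge0.$$

Suppose that $\tilde\vartheta\in\mathcal M$ arises from $\vartheta$ by multiplying some reciprocal zeros of $\theta$ by $e^{-\eta/N}$. Comparing spectral densities gives $\Gamma_n(\vartheta)\le e^{q\eta/N}\Gamma_n(\tilde\vartheta)$. Therefore

$$(3.9)\qquad n\log S_n(\vartheta)\ge n\log S_n(\tilde\vartheta)-q\eta R,\qquad R=n/N.$$

Let $\mathcal E_n$ be the event that $\sum_{t\le n/2}\varepsilon_t^2\ge n/3$ and $|\varepsilon|^2\le2n$. Its probability tends to one.

LEMMA 3.3. *Let $N\ge1$, $R=n/N$ and $0<\alpha\le1$. Let $F,h_1,\dots,h_{p+r}$ be power series with $F_0=1$. Suppose that their coefficients are holomorphic in $w\in\mathcal K^\epsilon$, and that on $\mathcal K^\epsilon$*

$$(3.10)\qquad \|F\|_1+N^{1/2}\|F-1\|_2+\sum_k\|h_k\|_2\le C.$$

*Suppose further that, for each $w\in\mathcal K$:*

(a) *$F$ is the series in* (3.2) *for some $\tilde\vartheta_w\in\mathcal M$;*

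(b) *the $h_k$ span the corresponding space $\mathcal V$, and their Gram matrix in $\mathbb C^n$ is at least $I/C$;*

(c) *$N\sum_{1\le k\le n/2}F_k^2\ge\alpha$.*

*Then, on $\mathcal E_n$ and outside an event of probability at most $C'/R$,*

$$\inf_{w\in\mathcal K}n\log S_n(\tilde\vartheta_w)\ge n\log|\varepsilon|^2+\alpha R/16.$$

*The constant $C'$ does not depend on $n$ or $N$.*

PROOF. Split $\varepsilon'F'F\varepsilon$ into its diagonal part and its off-diagonal part $O(w)$. The prime is the plain transpose, so $O$ is holomorphic.

On $\mathcal E_n$ and for $w\in\mathcal K$, condition (c) shows that the diagonal part is

$$\sum_t\varepsilon_t^2\sum_{k=0}^{n-t}F_k^2\ge|\varepsilon|^2+\alpha R/3.$$

By (3.10), the matrix $F'F-I=F'(F-I)+(F-I)'$ has Hilbert–Schmidt norm $O(R^{1/2})$. By (A1), the products $\varepsilon_s\varepsilon_t$, $s<t$, are orthonormal. Hence $E|O(w)|^2=O(R)$ on $\mathcal K^\epsilon$.

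For $w\in\mathcal K$ the vector $F\varepsilon$ is real, so (b) gives $|\Pi F\varepsilon|^2\le C\sum_k|h_k'F\varepsilon|^2$. Each $h_k'F\varepsilon$ is holomorphic, with second moment at most $\|F\|_1^2\|h_k\|_2^2$.

By Lemma 3.2 and Markov's inequality, both $\sup_{\mathcal K}|O|$ and $\sup_{\mathcal K}|\Pi F\varepsilon|^2$ are at most $\alpha R/24$ outside an event of probability $C'/R$. Then (3.8) gives $S_n(\tilde\vartheta_w)\ge|\varepsilon|^2+\alpha R/4$. Finally, $n\log(1+\alpha/(8N))\ge\alpha R/16$. □

We apply the lemma on dyadic shells around $\vartheta_0$, and then on the rest of $\mathcal M$.

*Shells.* Let $\mathcal S_N=\{\vartheta_{N,u}:u\in\mathcal U,\ 1\le\varrho(u)\le2\}$. For $\vartheta=\vartheta_{N,(\delta,c)}\in\mathcal S_N$, put $\tilde\vartheta=\vartheta_{N,(\delta,c+\eta)}$, where $\eta$ is added to every $c_{\lambda j}$. The series $F$ of $\tilde\vartheta$ is that of Lemma 3.1, with $c+\eta$ and $\gamma^{(n)}/R$ in place of $c$ and $\gamma$.

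The quantity $\delta'J\delta+\sum_\lambda\int_0^1|\kappa_{c_\lambda}|^2$ is continuous in $(u,\gamma)$. For $\gamma=0$ it vanishes only at $u=0$, because $\kappa_c$ is analytic and is identically zero only if $Q_c=Q_0$. By compactness and Lemma 3.1(i), there are $\alpha\in(0,1]$, $\eta_0\in(0,1]$, $M_0\ge2$ and $N_0$ such that (c) holds whenever $\eta\le\eta_0$, $R\ge M_0$ and $N\ge N_0$. The constant $\alpha$ does not depend on $\eta$, so we may fix

$$\eta=\min\{\eta_0,\alpha/(32q)\}.$$

Let $\mathcal K$ be the set of the resulting points $(\delta,c+\eta)$, and take $\epsilon=\eta/2$. As the $h_k$, take $z^k/(\phi_0\psi_{N,u})$ for $0\le k<p+r_0$, together with the $h_{\lambda k}$. These $p+r$ series lie in $\mathcal V$.

By Lemma 3.1(ii), the Gram matrix of their first $N$ entries is uniformly positive definite, after increasing $N_0$ if necessary. Further entries only increase it. This gives (b).

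On $\mathcal K^\epsilon$, every reciprocal zero near the circle has modulus at most $e^{-\eta/(2N)}$. The series $(1-\lambda e^{-c/N}z)^{-1}$ then has $\|\cdot\|_1=O(N)$ and $\|\cdot\|_2=O(N^{1/2})$, so the $h_k$ are bounded in $\|\cdot\|_2$. By the formulas in the proof of Lemma 3.1, each factor of $F$ is bounded in $\|\cdot\|_1$ and is within $O(N^{-1/2})$ of one in $\|\cdot\|_2$. Telescoping the product gives (3.10).

For the determinant, monotonicity and (3.4) give

$$D_n(\vartheta)\ge D_N(\vartheta)\ge\mu\log n-\mu\log R-C,\qquad\vartheta\in\mathcal S_N.$$

Combine this with (3.9) and Lemma 3.3. On $\mathcal E_n$, and outside an event of probability $C'/R$,

$$(3.11)\qquad \inf_{\mathcal S_N}\ell_n\ge n\log|\varepsilon|^2+\mu\log n+\alpha R/32-\mu\log R-C.$$

Let $M\ge2M_0$. Every point of $\mathcal N_{N_0}(2)\setminus\mathcal N_n(M)$ lies in a shell $\mathcal S_N$ with $N=2^iN_0$ for some $i\ge0$ and $R>M/2$. The exceptional probabilities of these shells sum to $O(1/M)$.

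*The remaining parameters.* The closure of $\mathcal S_*=\mathcal M\setminus\mathcal N_{N_0}(2)$ is compact and does not contain $\vartheta_0$. By (A2), the polynomial $\phi\theta_0-\phi_0\theta$ is nonzero at every point of this closure, and its degree is at most $p+q$. So one of the coefficients of $z,\dots,z^{p+q}$ in $\phi\theta_0/(\phi_0\theta)$ is nonzero.

Put $\tilde\vartheta=(\phi,\theta(e^{-\eta}\,\cdot))$. By compactness there is $\alpha_*\in(0,1]$ such that the series $F$ of $\tilde\vartheta$ satisfies $\sum_{k=1}^{p+q}F_k^2\ge\alpha_*$ for all small $\eta$ and all large $n$. Fix such an $\eta\le\alpha_*/(32q)$.

Apply Lemma 3.3 with $N=1$, with $w$ the coefficient vector of $\tilde\vartheta$, and with $h_k=z^{k-1}/(\phi_0\tilde\theta)$. For small $\epsilon$, the denominators have no zero in a fixed disc of radius greater than one, which gives (3.10). The first $p+r$ entries of the $h_k$ form a bounded unit triangular matrix, which gives (b). Since $D_n\ge0$, we obtain from (3.9) that, with probability tending to one,

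$$(3.12)\qquad \inf_{\mathcal S_*}\ell_n\ge n\log|\varepsilon|^2+\alpha_*n/32.$$

Finally, Proposition 3.1 and (3.4) give $\ell_n(\vartheta_0)=n\log|\varepsilon|^2+\mu\log n+O_P(1)$. Comparing this with (3.11) and (3.12) proves (i). □

3.4. *Proof of Theorem* 2.1(ii). Let $M'>2M$. For large $n$, the points $\vartheta_{n,u}$ with $2M\le\varrho(u)\le M'$ lie outside $\mathcal N_n(M)$. By Proposition 3.1, the probability that $L(u)<L(0)+1$ for some such $u$ is at most the upper limit in (i) with $K=1$. Letting $M'\to\infty$ and then $M\to\infty$ shows that $L$ attains its infimum almost surely.

We have $L_{\bar\lambda}(\bar c)=L_\lambda(c)$, and nonconjugate clusters vary independently in $\mathcal U$. So each $L_\lambda$ attains its infimum too.

For uniqueness we perturb the noise, in the spirit of Kim and Pollard [12] and Cox [4]. Fix $\lambda$. On $L^2[0,1]$, let $T_cf=f+\kappa_c*f$, let $\Pi_c$ be the projection onto the span of the $g_{c,k}$, and put

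$$\mathcal O_c=T_c^*(I-\Pi_c)T_c-I.$$

Test functions are taken from $C_c^\infty(0,1)$, and are real if $\lambda$ is real. For a test function $h$, replace $W$ by $W+s\int_0^\cdot h$. Then $X_c$ becomes $X_c+s\,\kappa_c*h$. Using $\int f\overline{X_c}\,dv=\int(T_c^*-I)f\,d\overline W$, we see that (2.3) becomes

$$(3.13)\qquad L_\lambda(c)+2s\operatorname{Re}\int_0^1\mathcal O_ch\,d\overline W+s^2\langle\mathcal O_ch,h\rangle.$$

The integral is defined pathwise by parts. It is continuous in $c$, and continuous in $h$ for the supremum norm.

Let $m(s)$ be the minimum of (3.13) over $\{c\in\mathcal C_\lambda:\max_j|c_j|\le M\}$. The function $m$ is locally Lipschitz, hence differentiable at almost every $s$. By Fubini's theorem, there is a fixed $s$ at which it is differentiable almost surely. By the Cameron–Martin theorem, the shifted and unshifted laws are equivalent. So $m$ is almost surely differentiable at zero.

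In that case $m'(0)=2\operatorname{Re}\int\mathcal O_ch\,d\overline W$ for every minimizer $c$ at $s=0$. Let $M$ run through the integers and $h$ through a countable dense set. Almost surely, any two global minimizers $c,c'$ then satisfy

$$(3.14)\qquad \operatorname{Re}\int_0^1(\mathcal O_c-\mathcal O_{c'})h\,d\overline W=0\qquad\text{for all test functions }h.$$

Let $Q^\dagger(s)=\overline{Q(-\bar s)}$, so that $Q^\dagger(\partial)$ is the formal adjoint of $Q(\partial)$. Put $P_c=Q_cQ_c^\dagger$. The transfer function of $T_c$ is $Q_\gamma/Q_c$. For $f\in C_c^\infty(0,1)$ we therefore have

$$T_cQ_c(\partial)f=Q_\gamma(\partial)f,\qquad T_c^*Q_c^\dagger(\partial)f=Q_\gamma^\dagger(\partial)f,\qquad \Pi_cQ_c^\dagger(\partial)f=0.$$

The second identity follows from the first by time reversal, and the third by integration by parts. For a test function $f$ and $h=(P_cP_{c'})(\partial)f$, these identities give

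$$(3.15)\qquad (\mathcal O_c-\mathcal O_{c'})h=\big(P_\gamma(P_{c'}-P_c)\big)(\partial)f.$$

Insert this in (3.14), and replace $f$ by $if$ as well if $\lambda$ is complex. We find that the distributional derivative of $W$ is annihilated on $(0,1)$ by $(P_\gamma(P_{c'}-P_c))(\partial)$. If $P_c\ne P_{c'}$, this is a nontrivial differential equation with constant coefficients, and $W$ would be smooth. Almost surely it is not, so $P_c=P_{c'}$.

The zeros of $P_c$ are the $-c_j$ and the $\bar c_j$. Since $\operatorname{Re}c_j\ge0$, they determine $c$ up to order. This proves uniqueness.

For the last assertion, take $c=\gamma+1$, $c'=\gamma$ and $f\ne0$ in (3.15). On the imaginary axis $P_c>P_\gamma\ge0$, so Plancherel's formula gives $\langle(\mathcal O_c-\mathcal O_\gamma)h,h\rangle<0$. By (3.13), the event $L_\lambda(c)<L_\lambda(\gamma)$ has positive probability after a sufficiently large shift. By equivalence of the laws, it has positive probability without the shift. □

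3.5. *Proof of Theorem* 2.1(iii). For large $n$, the criterion is continuous on the compact set $\mathcal N_n(M)$. By (i), its infimum over $\mathcal M$ is therefore attained with probability tending to one, and $(\hat\delta_n,\hat c_n)$ is tight.

We use the argmin theorem ([19], Theorem 3.2.2): if processes converge weakly, uniformly on compact sets, to a continuous process with an almost surely unique minimizer, then tight approximate minimizers converge in distribution to that minimizer. Proposition 3.1 gives the convergence. By (ii), the unique minimizer of $L$ is $(-J^{-1}Z,(\hat c_\lambda)_\lambda)$. The statement on $S_n(\hat\vartheta_n)$ follows from tightness and the second part of Proposition 3.1. □

**4. Conclusion.** The asymptotic theory of the exact Gaussian likelihood extends to the boundary of the invertibility region, for all orders and all multiplicities, without strengthening the assumptions on the innovations. The local limit comes from reading the residuals as nearly unstable autoregressions. The passage to the global maximizer comes from damping their roots.

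Some questions are not answered here. Convergence in distribution does not by itself give the limit of the probability that an estimated zero lies exactly on the circle. Deterministic regressors, overspecified orders and vector models are also outside our results.
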